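\documentclass[onecolumn,showpacs]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\vep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title{On the level spacings of generic integrable spin chains\\ of Haldane--Shastry and Heisenberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the level spacings of almost every Hamiltonian in two integrable hierarchies obey Poisson's law in the limit of many spins, as predicted by Berry and Tabor. The first hierarchy is that of the $\mathrm{su}(m)$ chains of Haldane--Shastry type. The second is spanned by the local conserved charges of the spin-$1/2$ XXZ chain with any anisotropy $\Delta>1$, at fixed momentum and nonzero magnetization density. Its members are interacting and translation invariant, and can be taken short-ranged and arbitrarily close to the XXZ Hamiltonian. The proof rests on a classification of the eigenstates by the real zeros of the fused transfer matrices, and on a three-lines inequality showing that the local charges separate typical eigenstates.
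\end{abstract}
\pacs{02.30.Ik, 05.45.Mt, 75.10.Pq}
\maketitle

The Berry--Tabor conjecture~\cite{BT} predicts that the spacings between consecutive levels of a generic integrable quantum system have Poisson's density $e^{-s}$. For spin chains this prediction is well supported numerically~\cite{Po} and is routinely used as a test of integrability. As far as we know, however, it has not been proved for any translation-invariant chain with short-range interactions. In this paper we prove it for almost every combination of the local conserved charges of the massive XXZ chain at nonzero magnetization, and for almost every analytic deformation of the dispersion relation of the chains of Haldane--Shastry (HS) type.

The result bears on the anomalous statistics of the latter chains. Enciso, Finkel and Gonz\'alez-L\'opez proved that their level density is Gaussian~\cite{EFG}, motivated by the evidence that their spacings are not Poissonian~\cite{FG05,BFGR}; in fact, they have only polynomially many distinct levels~\cite{FG15}. We shall see that an integrable perturbation of any size $e^{-o(N)}$, where $N$ is the number of spins, removes the anomaly. Numerical evidence for Poisson's law in random combinations of commuting operators appears in Refs.~\cite{Re,SSY}. Among the closest rigorous results are those on the pair correlation of systems with two or three degrees of freedom~\cite{EMM,Ma,KMW}, including the three-particle Sutherland model~\cite{Lu}. Poisson limits are also known for lattice points near rough random curves~\cite{Maj}, and for spins subject to independent random fields~\cite{BCMN,DH}.

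Let us first define the models. An $\mathrm{su}(m)$ motif, $m\ge2$, is a word $(\delta_1,\dots,\delta_{N-1})$ of zeros and ones without $m$ consecutive ones. The multiplets of a ferromagnetic chain of HS type are labeled by the motifs and have energies $\sum_j\delta_j\mathcal F(j)$, where $\mathcal F(j)$ is $j(N-j)$, $j$ or $j(j+\mathrm{const})$~\cite{EFG}. We count each multiplet once, and call $\sum_jj\delta_j \bmod N$ its momentum. The higher Hamiltonians (cf.~Ref.~\cite{TH}) are taken to act on the multiplets as the scalars
\begin{equation}\label{HS}
H_k=\sum_j\delta_j\,(j/N)^k,\qquad k\ge0 .
\end{equation}

For the periodic XXZ chain with $\Delta=\cosh\ga$, $\ga>0$, let $R(x)$ be the six-vertex $R$-matrix with weights
\[
\mathsf a(x)=2\sin\tfrac{x+i\ga}2,\qquad \mathsf b(x)=2\sin\tfrac{x-i\ga}2,\qquad \mathsf c=2\sin i\ga .
\]
The transfer matrices
\begin{equation}\label{T}
\mathsf T(x)=\operatorname{tr}_0\big[e^{i\vp\sigma_0^z}R_{0N}(x-\theta_N)\cdots R_{01}(x-\theta_1)\big]
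\end{equation}
commute, and are Hermitian for real $x,\vp,\theta_j$. The parameters $\vp,\theta_j$ are auxiliary. When they vanish we set $U(x)=\mathsf T(x+i\ga)/\mathsf a(x+i\ga)^N$, so that $U(0)$ is the lattice translation, and define the local charges by
\begin{equation}\label{XXZ}
i\log\big[U(0)^{-1}U(x)\big]=\sum_{k\ge1}H_kx^k,\qquad
H_1=\frac1{4\sinh\ga}\sum_j\big[\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta(\sigma_j^z\sigma_{j+1}^z-1)\big].
\end{equation}
For $k<N$ the charge $H_k$ is Hermitian, and is the sum of the translates of an operator acting on $k+1$ adjacent spins~\cite{Lue}, whose norm grows at most exponentially with $k$.

In both cases we shall study the integrable Hamiltonian
\begin{equation}\label{H}
H=H^{(0)}+\vep\sum_kg_k\,r^kH_k ,
\end{equation}
where $H^{(0)}$ is the original chain. ``Almost every'' will refer to independent standard Gaussian couplings $g_k$, which do not depend on $N$. For the XXZ chain and small $r$, the interactions in Eq.~\eqref{H} decay exponentially with the distance.

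Given $M$ levels $E_1\le\dots\le E_M$, we unfold them by averaging their counting function over a window:
\begin{equation}\label{eta}
\eta(E)=\frac1w\int_{E-w/2}^{E+w/2}\#\{i:E_i\le E'\}\,dE',\qquad s_i=\eta(E_{i+1})-\eta(E_i).
\end{equation}
Here $w=M^{-\vartheta}$, with any fixed $\vartheta\in(0,1)$.

\begin{thm}
For each $N$ fix $\vep\in(0,1]$, with $\log\vep=o(N)$, and a set $\Omega$ of $M$ levels, in one of the following two settings.

(i) $H^{(0)}$ is of HS type, the sum in Eq.~\eqref{H} runs over $k\ge0$, and $0<r<1$. The set $\Omega$ consists of all the motifs, or of those with a given momentum.

(ii) $H^{(0)}=H_1$ is the XXZ chain, the sum runs over $1\le k<N$, and $0<r<\ga/2$. The set $\Omega$ is a joint eigenbasis of the sector with a given momentum and $n$ down spins, where $n/N$ converges to a number in $(0,1/2)$.

Then, for almost every sequence $(g_k)$ and all $s>0$,
\begin{equation}\label{P}
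\lim_{N\to\infty}\frac1M\,\#\{i:s_i>s\}=e^{-s}.
\end{equation}
\end{thm}

Throughout, $N$ is large, $\La=\log N$, and $c,C$ are positive constants which may depend on the fixed parameters and change from line to line. A dot denotes a derivative, $\langle\cdot\rangle$ a mean value, and $\hat\la(k)=\int_0^{2\pi}e^{-ikx}d\la$ the Fourier coefficients of a measure on the circle.

We begin by reducing Poisson's law to two properties of \emph{pairs} of eigenstates. The underlying mechanism, that independent displacements turn a point set into a Poisson process, is classical~\cite{Do}. The levels of the Hamiltonian~\eqref{H} have the form
\[
E_\al=e_\al+g\cdot X_\al,\qquad X_\al=\big(\vep r^kH_k(\al)\big)_k\in\ell^2,\qquad\al\in\Omega .
\]

\begin{prop}\label{crit}
Let $cN\le\log M\le CN$ and $|e_\al|+|X_\al|\le N^C$. Suppose that the following holds on a subset $\Omega^*\subset\Omega$ with $|\Omega^*|/M\to1$.

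(A) $\min_{\al\ne\al'}|X_\al-X_{\al'}|\ge e^{-o(N)}$.

(B) There is a linear map $V$ into a Euclidean space, with $\|V\|\le M^{1/2}$, such that the vectors $Y_\al=VX_\al$ satisfy $c\le|Y_\al|\le C$. Moreover, for each $\kappa>0$ there is $c_\kappa>0$ such that $|Y_\al\cdot Y_{\al'}|>\kappa$ for at most $e^{-c_\kappa N}M^2$ pairs.

Then Eq.~\eqref{P} holds almost surely.
\end{prop}

\begin{proof}
The function $G(s)=M^{-1}\sum_i\min(s_i,s)$ is concave, and its right derivative is the quotient in Eq.~\eqref{P}. It therefore suffices to show that $G(s)\to1-e^{-s}$ almost surely for each $s$. Deleting $o(M)$ levels changes $\eta$ by a monotone function of total variation $o(M)$, and hence $G$ by $o(1)$. We can thus assume that $\Omega^*=\Omega$.

Fix an integer $J$. Call a pair $\al\ne\al'$ bad if $|Y_\al\cdot Y_{\al'}|>\kappa$, with $\kappa$ so small that the Gram matrix of at most $2J$ vectors without bad pairs has its spectrum in $[c,C]$. Let $K=e^{aN}$, with $a>0$ so small that $K^5\le\min(wM,e^{c_\kappa N})$, and put
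\[
u=K/M,\qquad\tau=K^2/M,\qquad b=1/(20J).
\]
We write $\lesssim$ for inequality up to a factor $e^{o(N)}$. Since $\tau\|V\|\le1/2$, we can decompose $g=g^0+\tau V^{\mathsf T}g^1$ into independent Gaussian vectors, with $g^1$ standard and $g^0$ of covariance at least $1/2$. Accordingly, $E_\al=E^0_\al+\tau g^1\cdot Y_\al$. By (A), the densities of $E_\al-E_{\al'}$ and $E^0_\al-E^0_{\al'}$, as well as their derivatives, are $\lesssim1$. Outside an event of probability $e^{-cN^2}$ we have $|E_\al|\le N^C$ and $|E_\al-E_\al^0|\le N\tau$ for all $\al$.

Divide the line into cells $I$ of length $u$, with an independent uniform offset. Only $\lesssim M/K$ cells matter. Let $n_I$ be the number of levels in $I$, and call $\mathcal C_I=\{\al:\operatorname{dist}(E_\al^0,I)\le N\tau\}$ the set of candidates. Summing over pairs we find that
\[
\Big\langle\sum_In_I^2\Big\rangle\lesssim MK,\qquad\Big\langle\sum_I|\mathcal C_I|^2\Big\rangle\lesssim MK^3,
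\]
and that the mean number of cells with a bad pair of candidates is $\lesssim MK^3e^{-c_\kappa N}$. Discard the latter cells, those with $|\mathcal C_I|>K^{2+b}$, and those with $n_I\notin[K^{1-b},K^{1+b}]$. The mean number of levels lost is $\lesssim MK^{-b}$.

Now condition on $g^0$ and the offset. Take a cell with at most $K^{2+b}$ candidates and no bad pair, and count only candidate levels. The joint density of any $j\le2J$ of them is at most $(C/\tau)^j$, and its logarithm has gradient $O(N/\tau)$ on $I^j$. Hence this density is constant on $I^j$ up to a factor $1+O(N/K)$, and $\langle n_I^{2J}\rangle\le CK^{2J(1+b)}$.

Regard $I$ as a circle. For $j\le J$ and $K^{-1-2b}\le t\le K^{-1+2b}$, let $Z_j$ be the number of $j$-element sets of levels in an arc of length $tu$, averaged over the position of the arc, and let $\bar Z_j=\binom{n_I}jt^j$. Each of $Z_j^2$, $Z_j\bar Z_j$, $\bar Z_j^2$ is a sum of nonnegative functions of at most $2J$ levels in $I$. Their means thus change by a factor $1+O(N/K)$ if the levels in $I$ are redrawn independently and uniformly. After redrawing, and given $n_I$, the mean of $Z_j$ is $\bar Z_j$. Its variance is at most $Ct(1+tn_I)^{2J}$, since two sets with $i\ge1$ common elements contribute $O(t^{2j-i+1})$. For the original levels we obtain
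\[
\big\langle(Z_j-\bar Z_j)^2\big\rangle\le CNK^{-1+8Jb}=CNK^{-3/5}.
\]
Let $t$ run over a geometric progression of ratio $1+1/N$, and discard also the cells in which $|Z_j-\bar Z_j|>1/N$ for some $j$ and $t$. This costs $\lesssim MK^{b-3/5}$ levels on average. By the Borel--Cantelli lemma, almost surely the remaining cells contain $M-o(M)$ levels.

In such a cell let $\tilde s_i$ be the circular spacings multiplied by $n_I/u$, and choose $t$ with $tn_I=s+o(1)$. Then $Z_j=s^j/j!+o(1)$, and the proportion of nonempty arcs is $n_I^{-1}\sum_i\min(\tilde s_i,tn_I)$. Bonferroni's inequalities give
\begin{equation}\label{bonf}
\Big|n_I^{-1}\sum_i\min(\tilde s_i,s)-(1-e^{-s})\Big|\le\frac{2s^J}{J!}+o(1).
\end{equation}

It remains to replace $\tilde s_i$ by $s_i$. Let $\varrho=n_I/u$ on each cell $I$. Averaged over the offset, $\int(\varrho-\dot\eta)^2$ equals $\sum_{\al,\al'}f(E_\al-E_{\al'})$, where $f$ is supported in $[-2w,2w]$ and satisfies $\int f=0$, $\int|f|\le4$, $f(0)\le2/u$. Its mean is therefore $\lesssim M^2(K^{-1}+w)$. By the Cauchy--Schwarz inequality and the Borel--Cantelli lemma, $\int|\varrho-\dot\eta|=o(M)$ almost surely. This integral bounds the sum of $|s_i-\tilde s_i|$ over the spacings interior to the cells, and there are only $o(M)$ other spacings. We conclude by summing Eq.~\eqref{bonf} with weights $n_I/M$ and letting $J\to\infty$.
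\end{proof}

To check (A) we shall need the following uniqueness principle. Its idea goes back to Szeg\H o's theorem on power series with finitely many distinct coefficients; see also Refs.~\cite{BEK,BSW}. Put $K_0=\lfloor N/\La^8\rfloor$.

\begin{lem}\label{sz}
Fix $a>0$ and let $\La^9\le A\le\La^{100}$. Let $\la$ be a real measure on the circle, of total variation at most $CN$, with $|\hat\la(k)|\le e^{-A^5}$ for $|k|\le K_0$. Suppose that its restriction to the arc $(x_0-A^4/N,\,x_0+a/N)$ consists of an integer mass $j$ at $x_0$ and at most one other atom, at a distance at least $e^{-A}$ from $x_0$. Then $j=0$.
\end{lem}

\begin{proof}
Let the arc have center $x_*$ and length $2t$. Let $x_1$ be the other atom, or $x_0+\pi$ if there is none. Evaluating the Chebyshev polynomial of degree $2K_0-2$ at $\cos\frac{x-x_*}2/\cos\frac t2$ we get a trigonometric polynomial $p$ of degree $K_0-1$. It is bounded by $1$ off the arc and by $e^{A^4}$ everywhere, while $p(x_0)\ge e^{cK_0A^2/N}\ge e^{cA\La}$. Integrating $p(x)(e^{ix}-e^{ix_1})$ against $\la$ yields $|j|\,e^{cA\La-A}\le CN$.
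\end{proof}

For (B) we shall use two standard inequalities. If $x_1,\dots,x_L$, with $L\le N$, are $c/N$-separated points of the circle and $\ell=\lfloor aN\rfloor$, the large sieve~\cite{Mo} shows that the linear map
\begin{equation}\label{Y}
Y(\delta)=\frac1N\Big(\sum_j\delta_je^{-ikx_j}\Big)_{\ell<k\le2\ell}\in\mathbb C^\ell=\mathbb R^{2\ell}
\end{equation}
has Euclidean norm $O(N^{-1/2})$. Next, let $\delta$ be a random binary word such that the conditional laws of $(\delta_j,\delta_{j+1},\dots)$, given any two values of $(\delta_1,\dots,\delta_i)$, are within $C2^{i-j}$ in total variation. Samson's inequality~\cite{Sa} states that $\operatorname{Prob}(|f-\langle f\rangle|>t)\le2e^{-ct^2}$ for every convex $1$-Lipschitz function $f(\delta)$. Hence, if each sum in Eq.~\eqref{Y} has variance at least $cN$,
\begin{equation}\label{conc}
\operatorname{Prob}\big(|Y-\langle Y\rangle|\notin[c,C]\big)\le e^{-cN},\qquad
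\operatorname{Prob}\big(|(Y-\langle Y\rangle)\cdot v|>\kappa\big)\le2e^{-c\kappa^2N}\quad(|v|\le C).
\end{equation}

We can now prove part (i) of the theorem. Associate with a motif the measure $\mu$ having mass $\delta_j$ at $x_j=j/N$. Expanding the exponential, we see that $\hat\mu(k)$ is a linear functional of $X_\al$ of norm at most $e^{|k|/r}/\vep$. If two distinct motifs had $|X_\al-X_{\al'}|\le e^{-\kappa N}$ with $\kappa>0$ fixed, Lemma~\ref{sz} with $A=\La^9$ would apply to $\mu-\mu'$ at the first point where they differ, since the arc $(1,2\pi)$ is empty. This contradiction proves (A).

In a uniformly random motif each entry vanishes with probability at least $1/2$ given the previous ones, and after a zero the future is independent of the past. Samson's hypothesis thus holds. Given the even entries, the odd entries lying between two zeros are independent fair bits, so that $\hat\mu(k)$ has variance at least $cN$. We may subtract from the vectors $X_\al$ their mean, since this merely translates the spectrum. Equation~\eqref{conc} with $a$ small then gives (B).

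Finally, each momentum sector contains a fraction $e^{-O(\sqrt N)}$ of the motifs, so that the same estimates hold in it. Indeed, one can overwrite the first $C\sqrt N$ entries with $\lceil\sqrt N\,\rceil$ isolated ones, and reach every momentum by sliding them one step at a time. This completes the proof of (i).

We turn to the main part of the paper, the XXZ chain, for which we first need a rigorous substitute for the motifs. Let $d=N-2n\ge cN$, and allow for the moment arbitrary real $\vp,\theta_j$. Write $f^{[j]}(x)=f(x+ij\ga)$ and $\phi(x)=\prod_j2\sin\frac{x-\theta_j}2$, and let $\|f\|$ be the supremum of $|f|$ on the strip $|\Im x|\le\ga$.

For generic parameters the Bethe vectors form a basis of the sector with $n$ down spins~\cite[Sec.~4]{TV}. By continuity, for all parameters every eigenvalue $T$ of $\mathsf T$ in this sector satisfies
\begin{equation}\label{TQ}
TQ=e^{i\vp}\phi^{[1]}Q^{[-2]}+e^{-i\vp}\phi^{[-1]}Q^{[2]},\qquad Q(x)\propto e^{-inx/2}q(e^{ix}),
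\end{equation}
with a nonzero polynomial $q$ of degree at most $n$. Since $T/\phi\to2\cosh(d\ga/2+i\vp)$ as $x\to i\infty$, this is a triangular system for the coefficients $q_j$, with diagonal entries
\[
2\cosh(d\ga/2+i\vp)-2\cosh(d\ga/2+2j\ga+i\vp).
\]
These exceed $1$ in modulus for $j\ge1$. We can therefore take $q_0=1$, and then $q$ is unique, with
\begin{equation}\label{q}
|q_j|\le e^{CN^2},\qquad|q_j-q_j'|\le e^{CN^2}\|T-T'\| .
\end{equation}
A prime will always refer to a second eigenvalue. As Eq.~\eqref{TQ} is real, uniqueness allows us to write $Q=\prod_{j=1}^n2\sin\frac{x-x_j}2$, with a set of roots invariant under conjugation.

The eigenvalues of the fused transfer matrices are the real entire functions~\cite{KR,KLWZ}
\begin{equation}\label{Tl}
T_l=Q^{[l+1]}Q^{[-l-1]}\sum_{j=-l,-l+2,\dots,l}\frac{e^{ij\vp}\phi^{[j]}}{Q^{[j+1]}Q^{[j-1]}} .
\end{equation}
They satisfy $T_{-1}=0$, $T_0=\phi$, $T_1=T$ and $T_l^{[1]}T_l^{[-1]}=T_{l-1}T_{l+1}+\phi^{[l+1]}\phi^{[-l-1]}$. We normalize them as $B_l=T_l/O_l$, where
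\[
\log O_l(x)=\frac{N(l+1)\ga}2-\sum_{j=1}^N\sum_{k\ge1}\frac{e^{-k(l+1)\ga}\cos k(x-\theta_j)}{k\cosh k\ga},\qquad|\Im x|<(l+2)\ga .
\]
Comparison of Fourier series gives $O_l^{[1]}O_l^{[-1]}=O_{l-1}O_{l+1}=\phi^{[l+1]}\phi^{[-l-1]}$, whence
\begin{equation}\label{B}
B_l^{[1]}B_l^{[-1]}=1+y_l,\qquad y_l=B_{l-1}B_{l+1},\qquad|\Im x|<(l+1)\ga .
\end{equation}
We have $B_0=\prod_jb(x-\theta_j)$ for a fixed function $b$, antiperiodic under $x\mapsto x+2\pi$, which plays the role of a Blaschke factor for the strip. Indeed, its Fourier series shows that
\begin{equation}\label{Ga}
b^{[1]}=e^{-2\pi i\Gamma},\qquad\Gamma=\tfrac12\,\cK*\lfloor\cdot/2\pi\rfloor,\qquad\cK(x)=\frac1{2\ga\cosh(\pi x/2\ga)},
\end{equation}
the convolution being taken over the line. The Fourier transform of $\cK$ is $1/\cosh k\ga$, and $\dot\Gamma$ is even, periodic and positive.

For $l\ge N^3$ we have
\begin{equation}\label{inf}
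B_l(x)=\frac{\cos(xd/2-l\vp-\chi)}{|\sinh(d\ga/2+i\vp)|}+R_l(x),\qquad
\|R_l\|\le e^{CN^2-\ga l},\quad\|R_l-R_l'\|\le e^{CN^2-\ga l}\|B_1-B_1'\|,
\end{equation}
where $e^{i\chi}$ is the unimodular number $q_n$ times a phase independent of the eigenvalue. To see this, choose $y\in(\ga,2\ga)$ so that the lines $\Im x\in\pm y+\ga\ZZ$ stay at a distance $c/N$ from the roots of $Q$ and $Q'$. On these lines $|q(e^{ix})|$ and $|q'(e^{ix})|$ exceed $N^{-CN}$. For $\Im x=\pm y$ and $j\ge0$, the $j$-th term of the sum~\eqref{Tl} is a fixed phase times
\[
q_n\,e^{j(d\ga/2+i\vp)}e^{-ixd/2}\big[1+O(e^{CN^2-\ga j})\big].
\]
By Eq.~\eqref{q}, the remainder is Lipschitz in $T$ with a constant of the same form. The terms with $j<0$ are obtained by conjugation, and $Q^{[l+1]}Q^{[-l-1]}/O_l$ equals $e^{-d(l+1)\ga/2}$ up to a remainder of the same kind with $j=l$. Summing the geometric series and using the maximum principle we arrive at Eq.~\eqref{inf}.

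Excited states are commonly described through the zeros of the $T_l$, under assumptions on their location~\cite{KP}. The next result determines this location for every eigenvalue. It is a rigorous counterpart of the string hypothesis~\cite{Ga}.

\begin{prop}\label{holes}
For $l\ge1$ the zeros of $B_l$ in $|\Im x|\le\ga$ are real and simple. Their number $P_l$ per period satisfies $d\le P_l\le N$, and equals $d$ for large $l$. They have an increasing enumeration $(h_{l,j})_{j\in\ZZ}$, unique up to even shifts of $j$, such that
\begin{equation}\label{fac}
B_l(x)=e^{\om_l(x)}\prod_{j=1}^{P_l}b(x-h_{l,j}),\qquad\om_l=O(e^{-cN})\quad\text{for }|\Im x|\le\tfrac53\ga,
\end{equation}
with $\om_l$ real and periodic. Put $P_0=N$, $h_{0,j}=\theta_j$, $\om_0=0$, $\cN_l(x)=\sum_{j=1}^{P_l}\lfloor(x-h_{l,j})/2\pi\rfloor$ and
\begin{equation}\label{z}
z_l=\sum_{t=l\pm1}\Big[\tfrac12\,\cK*\cN_t+\tfrac i{4\pi}\big(\om_t^{[1]}-\om_t^{[-1]}\big)\Big].
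\end{equation}
Then $z_l(h_{l,j})\in\ZZ+\frac12$. The function $z_l$ is real, with $\dot z_l=O(N)$ for $|\Im x|\le\ga/2$ and $\operatorname{Re}\dot z_l\ge cN$ for $|\Im x|\le c$.
\end{prop}

\begin{proof}
By Eq.~\eqref{B} and the maximum principle, $\|B_l\|^2\le1+\|B_{l-1}\|\,\|B_{l+1}\|$. Thus $\|B_{l-1}\|>\|B_l\|+1$ would imply $\|B_{l-2}\|>\|B_{l-1}\|+1$, and eventually $\|B_{-1}\|>0$. Hence
\begin{equation}\label{slope}
\|B_{l-1}\|\le\|B_l\|+1 .
\end{equation}

Call $l$ good if $\|B_l\|\le2$, the zeros of $B_l$ in the strip satisfy $|\Im x|\le\ga/4$, and $P_l\ge P_{l+1}\ge d$, counting multiplicities. All large $l$ are good, with $P_l=d$, by Eq.~\eqref{inf}. Suppose that all $t>l$ are good. A factor $b(x-h)$ with $h$ real, or $b(x-h)b(x-\bar h)$ with $|\Im h|\le\ga/4$, is unimodular on the boundary of the strip. By Hopf's lemma its modulus is at most $e^{-c(\ga-|\Im x|)}$ inside. Dividing out the zeros and using Eq.~\eqref{slope} we obtain
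\begin{equation}\label{small}
|B_{t+1}(x)|\le2e^{-cN(\ga-|\Im x|)},\qquad|y_t(x)|\le8e^{-cN(\ga-|\Im x|)},\qquad t\ge l .
\end{equation}
In particular $\|B_l\|\le2$, by Eq.~\eqref{B}. If $t\ge l$ and $B_t(x)=0$ with $0<\Im x\le3\ga/2$, then $y_t(x-i\ga)=-1$, which forces $\Im x\le C/N$.

We next count the zeros per period of $1+y_{l+1}=B_{l+1}^{[1]}B_{l+1}^{[-1]}$ in $\ga/2<\Im x<3\ga/2$. There are at least $P_{l+1}$. On the lower edge $y_{l+1}$ is exponentially small. On the upper edge it is exponentially large, because for real $x$ and $t=l,l+2$
\[
B_t(x+\tfrac32i\ga)=\frac{1+y_t(x+\frac12i\ga)}{B_t(x-\frac12i\ga)} .
\]
By reality and the argument principle, the argument of $B_t$ decreases by $\pi P_t$ along a period of the upper edge. The number of zeros is therefore $(P_l+P_{l+2})/2$. Hence $P_l-P_{l+1}\ge P_{l+1}-P_{l+2}\ge0$, and $l$ is good. By induction every $l$ is good.

The quotient of $B_l$ by the product in Eq.~\eqref{fac} is real, periodic and without zeros in the strip. Moving one $h_{l,j}$ by $2\pi$ changes its sign, so we can take it positive. Its logarithm satisfies
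\begin{equation}\label{om}
\om_l^{[1]}+\om_l^{[-1]}=\log(1+y_l),
\end{equation}
and the bound on $\om_l$ follows from Eq.~\eqref{small} by Fourier series. Define $z_l$ by Eq.~\eqref{z}, with $\sum_j\Gamma(x-h_{t,j})$ in place of $\frac12\cK*\cN_t$. The bounds on $\dot z_l$ are then clear, and
\[
B_lB_l^{[2]}=1+y_l^{[1]}=1+e^{-2\pi iz_l}\sqrt{(1+y_{l-1})(1+y_{l+1})}\,.
\]
At a zero $h$ of $B_l$ both $y_{l\pm1}$ vanish, so that $z_l(h)\in\ZZ+\frac12$. Since $\operatorname{Re}\dot z_l>0$ near the real axis, $h$ is real and simple.
\end{proof}

We call the real solutions of $z_l\in\ZZ+\frac12$ the \emph{vacancies} of layer $l$. They are spaced by amounts between $c/N$ and $C/N$, and there are $L_l=(P_{l-1}+P_{l+1})/2$ of them per period. The $h_{l,j}$ are the \emph{holes}, the other $\nu_l=L_l-P_l$ vacancies are the \emph{particles}, and the $z_l(h_{l,j})$ are the \emph{quantum numbers}. Summation by parts gives $\sum_ll\nu_l=n$. Note that by re-enumerating the holes of layer $l+1$ we can add any integer to $z_l$. Finally, set $F=\sum_{j=1}^{P_1}\sum_{k=1}^N\Gamma(h_{1,j}-\theta_k)$.

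\begin{lem}\label{uniq}
If two eigenvalues have the same $P_l$ and the same quantum numbers for all $l\ge1$, and $|F-F'|\le1$, they are equal. Moreover, every eigenvalue of $\mathsf T$ in the sector is simple.
\end{lem}

\begin{proof}
Let $v_{l,j}=h_{l,j}-h'_{l,j}$ and $\xi=\min\big(1,\sup|v_{l,j}|+\sup\|B_l-B_l'\|\big)$. By Eqs.~\eqref{small} and~\eqref{om}, $\om_l-\om_l'=O(e^{-cN}\xi)$. The mean value theorem then gives the discrete Laplace equation
\begin{equation}\label{lap}
\sum_{t=l\pm1}\sum_{k=1}^{P_t}W_{lj,tk}\,(v_{l,j}-v_{t,k})=O(e^{-cN}\xi),\qquad v_{0,k}=0,
\end{equation}
with symmetric weights $c\le W\le C$. For $l\ge S=N^3$, Eq.~\eqref{inf} and the sign convention in Eq.~\eqref{fac} yield
\[
v_{l,j}=\frac2d\,(\chi-\chi'+2\pi k_l)+O(e^{-N}\xi),\qquad k_l\in\ZZ .
\]
Consider the flux $\Phi_l=\sum_{j,k}W_{lj,(l-1)k}(v_{l,j}-v_{l-1,k})$. We have $\Phi_1=F-F'$ and $\Phi_{l+1}-\Phi_l=O(e^{-cN})$, so that $|\Phi_{S+1}|\le2$. This implies $k_{S+1}=k_S$, and Eq.~\eqref{lap} then gives $k_l=k_S$ for all $l\ge S$.

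Multiply Eq.~\eqref{lap} by $v_{l,j}$ and sum over $j$ and $l\le S$. Summing by parts, the energy $\sum W(v_{l,j}-v_{l-1,k})^2$ of the first $S$ layers is at most $e^{-cN}\xi\max_{l\le S}|v_{l,j}|$. Since $v_{0,k}=0$, it is also at least $cS^{-1}\max_{l\le S}v_{l,j}^2$. Thus $v_{l,j}=O(e^{-cN}\xi)$ for $l\le S$, and hence for all $l$. Equation~\eqref{fac} now gives $\xi\le e^{-cN}\xi$, so that $\xi=0$.

The spectrum is simple for generic parameters, since as $e^{i\vp}\to\infty$ the matrix $e^{-i\vp}\mathsf T$ becomes triangular, with diagonal entries $\prod_j2\sin\frac12(x-\theta_j\pm i\ga)$. A multiple eigenvalue would therefore be the common limit of two distinct eigenvalues at nearby real parameters. Close to the limit, these can be given the same quantum numbers for $l\le n+1$, with $|F-F'|\le1$. The higher layers have no particles, so their quantum numbers can be matched successively by re-enumeration. This contradicts the first assertion.
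\end{proof}

From now on $\vp=\theta_j=0$, and we shall describe a typical eigenstate. Choose a standard enumeration by requiring that $h_{1,1}\in[0,4\pi)$ and, successively, $z_l(h_{l,1})=\frac12$. The \emph{pattern} of layer $l$ is the word recording which of the vacancies $z_l=\frac32,\dots,L_l+\frac12$ are particles. Since $F=O(N^2)$, by Lemma~\ref{uniq} at most $CN^2$ eigenstates share all their patterns.

Define $\beta$ by $\tanh\beta=d/N$, and let
\[
p_l=\frac{\sinh^2\beta}{\sinh^2(l+1)\beta}\le\min\big(\tfrac14,\,e^{-2\beta l}\big).
\]
These are the infinite-temperature filling fractions of the thermodynamic Bethe ansatz~\cite{Ga}, and the count below is akin to one known for box-ball systems~\cite{KTT,FGa}. For each $l$ draw an infinite word, all letters being independent and equal to ``particle'' with probability $p_l$. Since $1-p_l=p_l/\sqrt{p_{l-1}p_{l+1}}$ with $p_0=1$, the probability that these words begin with the patterns of a given eigenstate telescopes:
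\[
\prod_{l\ge1}p_l^{\nu_l}(1-p_l)^{P_l}=\frac{e^{\beta d}}{(2\cosh\beta)^N}\ge\frac1{N+1}\binom Nn^{-1}.
\]
Different families of patterns give disjoint events. Indeed, $P_l=d$ for large $l$, the pattern of layer $l$ ends at its $P_l$-th hole, and $P_{l-1}=2L_l-P_{l+1}$. Also $M\ge\binom Nn/2N$, as almost all translation orbits of spin configurations have length $N$. We conclude that
\begin{equation}\label{count}
\frac1M\,\#\{\al\in\Omega\text{ with patterns in }\mathcal A\}\le CN^4\operatorname{Prob}(\text{the words begin with a member of }\mathcal A)
\end{equation}
for every set $\mathcal A$ of families of patterns.

By Eq.~\eqref{count} and Hoeffding's inequality, all but $o(M)$ states are \emph{typical} in the following sense. There are no particles in the layers $l\ge\La^2$. In every layer, any $j\le L_l$ consecutive vacancies include $p_lj+O(N^{2/3})$ particles, and any $2\La^2$ consecutive vacancies include a hole.

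We shall use two consequences of the analyticity of $z=z_l$. First, Poisson summation and a shift of the contour give
\begin{equation}\label{poi}
\sum_{\text{vacancies}}e^{-ikx}=\hat{\dot z}(k)+O(e^{-cN})\quad(|k|\le cN),\qquad\hat{\dot z}(k)=O(Ne^{-\ga|k|/2}),
\end{equation}
the sum running over one period. Second, by truncating and rounding Fourier series we see that the functions $z_l$, taken modulo the additive constant $L_l$, have a \emph{net} of any prescribed precision $e^{-\La^C}$ with $\exp(\La^{O(1)})$ elements.

Let us now relate the holes to the charges. By Eqs.~\eqref{XXZ}, \eqref{Ga} and~\eqref{fac}, the function $\Psi_\al(x)=\sum_kkH_k(\al)x^{k-1}$ is given by
\begin{equation}\label{Psi}
\Psi_\al(x)=2\pi\sum_{j=1}^{P_1}\dot\Gamma(x-h_{1,j})+i\,\partial_x\log\big(O_1^{[1]}/\phi^{[2]}\big)+O(e^{-cN}),
\end{equation}
and is holomorphic and $O(N)$ for $|\Im x|\le\ga/2$. In particular, $|e_\al|+|X_\al|\le CN$. The variable $\tanh(\pi x/2\ga)$ maps the latter strip onto the unit disk. Truncating the Taylor series in this variable at order $K\le N-2$, we find that
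\begin{equation}\label{cont}
\Psi_\al(x)=v_K(x)\cdot X_\al+O(Ne^{-cK}),\qquad|v_K(x)|\le C^K/\vep,\qquad-\pi\le x\le\pi,
\end{equation}
with $v_K$ independent of $\al$.

This suffices to check (B). The second term in Eq.~\eqref{Psi} is holomorphic for $|\Im x|<2\ga$, so its Fourier coefficients are $O(Ne^{-3\ga|k|/2})$. Take $\ell=\lfloor aN\rfloor$ and $K=C\ell$, with $C$ large and then $a$ small. Multiplying the $k$-th Fourier coefficient of Eq.~\eqref{cont} by $\cosh(k\ga)/\pi N$, we obtain a map $V$ of norm at most $M^{1/2}$ such that
\[
VX_\al=\frac1N\Big(\sum_{j=1}^{P_1}e^{-ikh_{1,j}}\Big)_{\ell<k\le2\ell}+o(1).
\]
Replacing $z_1$ by an element of a net of precision $e^{-\La^2}$ changes this vector by $o(1)$. For each element of the net it is a function~\eqref{Y} of the first pattern. For the random word its mean is $o(1)$ by Eq.~\eqref{poi}, and Eq.~\eqref{conc} applies because $p_1\ge c$. A union bound over the net and Eq.~\eqref{count} give (B).

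Condition (A) is more delicate. By Eq.~\eqref{Psi} the local charges only see the first layer, which is why they do not determine a state at the macroscopic level~\cite{IQDB}. We must show that the \emph{precise} positions of the holes in this layer determine all the other layers. The first step is a rigidity property of a single layer. We write $u_l=\cN_l-\cN_l'$ and $D_l=z_l-z_l'$.

\begin{lem}\label{rig}
There is a set $\Omega^*$ of $M-o(M)$ typical states with the following property. Let $\al,\al'\in\Omega^*$ and $1\le l\le\lceil\La^2\rceil$. If $P_l=P_l'$ and $\|\cK*u_l\|_\infty\le e^{-N/\La^7}$ for some enumeration of the holes, then $z_l(h_{l,j})-z_l'(h'_{l,j})$ does not depend on $j$.
\end{lem}

\begin{proof}
Let $\al,\al'$ be typical states satisfying the hypothesis, and drop the index $l$. The counting measures $\mu,\mu'$ of the holes satisfy $\mu-\mu'=\dot u$, so that
\begin{equation}\label{low}
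|\hat u(k)|+|\hat\mu(k)-\hat\mu'(k)|\le e^{-K_0},\qquad|k|\le K_0 .
\end{equation}
Say that the two states \emph{match} if $D$ is within $o(1)$ of a constant integer, and the resulting pairing of nearby vacancies takes holes to holes. In this case $u$ equals a fixed integer, apart from an error of at most $1$ on a set of measure $o(1)$. That integer is zero by Eq.~\eqref{low}, so $h_j$ is paired with $h_j'$ and the conclusion holds.

Suppose first that $p\le N^{-1/8}$, so that $\nu,\nu'\le2N^{7/8}$. Let $\la$ be the difference of the counting measures of the particles. By Eqs.~\eqref{poi} and~\eqref{low},
\begin{equation}\label{part}
\hat\la(k)=\hat{\dot D}(k)+O(e^{-K_0}),\qquad|k|\le K_0,
\end{equation}
which is $O(e^{-cK_0})$ for $|k|\ge K_0/2$. Let $x_0$ be a particle of one state only. Integrate $e^{i\lceil K_0/2\rceil x}\prod(e^{ix}-e^{ix_j})$ against $\la$, the product running over all the other particles of both states. At most one of these is closer to $x_0$ than $c/N$. It follows that $x_0$ lies within $N^{C(\nu+\nu')}e^{-cK_0}\le e^{-cK_0/2}$ of a particle of the other state. Hence $\nu=\nu'$, and Eq.~\eqref{part} and analyticity give $\dot D=O(e^{-cK_0})$. If $\nu>0$ the states match, and if $\nu=0$ the conclusion is trivial.

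Suppose next that $p>N^{-1/8}$ and that the states do not match. By typicality,
\[
\hat\mu(k)=(1-p)\,\hat{\dot z}(k)+O\big((1+|k|)N^{2/3}\big).
\]
Equation~\eqref{low} and analyticity then give $\dot D=O(N^{2/3}\La^2)$. Let $\tau=\max_x\operatorname{dist}(D(x),\ZZ)$. We claim that the letters of the pattern of $\al$ at some $\lceil N^{1/4}\rceil$ positions, together with these positions, belong to a fixed list of $\exp(\La^{O(1)})$ possibilities. We distinguish two cases.

If $\tau<e^{-\La^{54}}$, take $A=\La^9$. Move the vacancies of both states to those of a net element approximating $z$ with precision $e^{-A^6}$. Then $\mu-\mu'$ becomes a nonzero measure $\la$, with masses $0,\pm1$, that satisfies the Fourier hypothesis of Lemma~\ref{sz}. By repeated use of that lemma, every arc of length $A^4/N$ contains an atom of $\la$, since otherwise $\la$ would vanish identically. The same argument, applied to differences, shows that $\la$ is determined by the net element and by its restriction to one fixed arc of that length. The sign of each atom tells whether $\al$ has a hole or a particle there, and the claim follows.

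If $\tau\ge e^{-\La^{54}}$, there is an arc $I$ of length $N^{-7/10}$, from a fixed family of at most $N$ arcs, on which $\operatorname{dist}(D,\ZZ)\ge\tau/2$. For $\tau=1/2$ this follows from the bound on $\dot D$. For $\tau<1/2$ the function $D$ is periodic, with nonconstant Fourier modes bounded by $C\min(\tau,Ne^{-\ga|k|/2})$, so that $|\dot D|\le\La^C\tau$. Take $A=\La^{55}$, and move the vacancies of each state to those of its own net element of precision $e^{-A^6}$. In $I$ the two sets of vacancies are at a distance at least $e^{-A}$ from each other. Applying Lemma~\ref{sz} repeatedly to differences, we see that the transported measure $\mu-\mu'$ is determined on the first half of $I$ by the two net elements and by its restriction to the initial subarc of length $A^4/N$. This fixes the pattern of $\al$ at $cN^{3/10}$ positions, which proves the claim.

Each entry of the list has probability at most $(1-p)^{N^{1/4}}\le e^{-N^{1/8}}$. By Eq.~\eqref{count}, only $o(M)$ states fit an entry for some $l$, and we remove them.
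\end{proof}

We can now prove (A), on the intersection of this set $\Omega^*$ with the one used for (B). Fix $\kappa>0$, and let two of its states satisfy $|X_\al-X_{\al'}|\le e^{-\kappa N}$. We have to show that $\al=\al'$.

Equation~\eqref{cont}, with $K$ a small multiple of $N$, gives $\Psi_\al-\Psi_{\al'}=O(e^{-cN})$ on $[-\pi,\pi]$. The two states have the same momentum, so the quotient of their eigenvalues of $U(x)$ is $1+O(e^{-cN})$ there. By Eq.~\eqref{fac}, this quotient is $\exp[-i\pi\,\cK*u_1+O(e^{-cN})]$. Hence $P_1=P_1'$ and, after an even shift of the enumeration,
\begin{equation}\label{base}
\|\cK*u_1\|_\infty\le e^{-cN}.
\end{equation}

We show by induction on $l\le\lceil\La^2\rceil$ that the holes of $\al'$ can be enumerated so that the quantum numbers agree in the layers $1,\dots,l$, with $P_t=P_t'$ for $t\le l+1$ and $\|\cK*u_t\|_\infty\le e^{-N/\La^7}$ for $t\le l$. This is true for $l=0$. Assume it for some $l<\lceil\La^2\rceil$, and put
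\[
\xi_t=e^{-N/\La^4}+\max_{t'\le t}\|u_{t'}\|_1,\qquad
\|u_t\|_1=\int_0^{2\pi}|u_t|\,dx=\sum_{j=1}^{P_t}|h_{t,j}-h'_{t,j}| .
\]
Recall that $u_0=0$ and that, by Eq.~\eqref{z},
\begin{equation}\label{D}
D_t=\tfrac12\,\cK*(u_{t-1}+u_{t+1})+O(e^{-cN}).
\end{equation}

For $1\le t\le l$, the equality of the quantum numbers gives $|D_t|\le CN\xi_t$ at the holes of $\al$, and every point is within $C\La^2/N$ of such a hole. On the other hand, $D_t$ is within $\xi_0$ of a trigonometric polynomial of degree $N/\La^3$. Bernstein's inequality therefore yields $\|D_t\|_\infty\le CN\xi_t$. From Eqs.~\eqref{base} and~\eqref{D} we obtain
\begin{equation}\label{up}
\|\cK*u_{t+1}\|_\infty\le CN\xi_t,\qquad0\le t\le l .
\end{equation}

Next, for $1\le t\le l$ and $x$ between $h_{t,j}$ and $h'_{t,j}$, the two terms of
\[
D_t(x)=\big[z_t(x)-z_t(h_{t,j})\big]+\big[z_t'(h'_{t,j})-z_t'(x)\big]
\]
have the sign of $h'_{t,j}-h_{t,j}$. Consequently,
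\[
\int_0^{2\pi}D_tu_t\,dx=\sum_{j=1}^{P_t}\int_{h_{t,j}}^{h'_{t,j}}D_t\,dx\ge cN\sum_{j=1}^{P_t}(h_{t,j}-h'_{t,j})^2\ge c\,\|u_t\|_1^2 .
\]
Insert Eq.~\eqref{D} in the left-hand side, move the convolution onto $u_t$ and use Eq.~\eqref{up}. The result is the three-lines inequality
\begin{equation}\label{three}
\xi_t^2\le CN\,\xi_{t-1}\,\xi_{t+1},\qquad1\le t\le l .
\end{equation}

Each $u_t$ has oscillation $O(N)$ and the same mean as $\cK*u_t$. Hence $\xi_l\le CN$ and, by Eq.~\eqref{up}, $\xi_{l+1}\le CN^2$. By Eq.~\eqref{three} the sequence $\log\xi_t+\frac12t^2\log(CN)$ is convex for $0\le t\le l+1$, so that
\[
\log\xi_l\le-\frac N{(l+1)\La^4}+C(l+1)\La\le-\frac N{2\La^6}.
\]
Equation~\eqref{up} now shows that Lemma~\ref{rig} applies to layer $l+1$. The quantum numbers of that layer thus differ by a constant integer. In particular $L_{l+1}=L'_{l+1}$ and $P_{l+2}=P'_{l+2}$, and we remove the constant by re-enumerating layer $l+2$. This closes the induction.

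The remaining layers of both states contain no particles, so their quantum numbers can also be matched. Moreover, $|F-F'|\le CN\xi_1\le1$. Lemma~\ref{uniq} gives $\al=\al'$, which establishes (A). Part (ii) of the theorem now follows from Proposition~\ref{crit}.

To summarize, we have proved Poisson's spacing law for almost every member of the HS and massive XXZ hierarchies. Two facts are responsible for it: the conserved charges of typical eigenstates are nearly orthogonal after a linear change of variables, and they differ by at least $e^{-o(N)}$, far more than the mean level spacing. For the XXZ chain both were derived from Proposition~\ref{holes} and Lemma~\ref{uniq}, which label all eigenstates of nonzero magnetization density without any assumption on the Bethe roots.

Several problems are left open. The theorem does not cover $\vep=0$. For the chains of HS type its conclusion is then false, while for the nearest-neighbor XXZ chain it is expected to hold but seems to require arithmetic information of a different kind. Our argument also does not reach zero magnetization or the range $|\Delta|\le1$, where the estimate~\eqref{small} is no longer available. On the other hand, Proposition~\ref{crit} does not depend on the model, and it is natural to try to verify its hypotheses for chains of higher rank and for Inozemtsev's elliptic chain.

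\begin{thebibliography}{99}
\bibitem{BT} M. V. Berry and M. Tabor, Proc. R. Soc. Lond. A \textbf{356}, 375 (1977).
\bibitem{Po} D. Poilblanc, T. Ziman, J. Bellissard, F. Mila, and G. Montambaux, Europhys. Lett. \textbf{22}, 537 (1993).
\bibitem{EFG} A. Enciso, F. Finkel, and A. Gonz\'alez-L\'opez, arXiv:1005.3202.
\bibitem{FG05} F. Finkel and A. Gonz\'alez-L\'opez, arXiv:cond-mat/0509032.
\bibitem{BFGR} J. C. Barba, F. Finkel, A. Gonz\'alez-L\'opez, and M. A. Rodr\'{\i}guez, arXiv:0804.3685.
\bibitem{FG15} F. Finkel and A. Gonz\'alez-L\'opez, arXiv:1501.05223.
\bibitem{Re} A. Rela\~no, J. Dukelsky, J. M. G. G\'omez, and J. Retamosa, Phys. Rev. E \textbf{70}, 026208 (2004).
\bibitem{SSY} J. A. Scaramazza, B. S. Shastry, and E. A. Yuzbashyan, arXiv:1604.01691.
\bibitem{EMM} A. Eskin, G. Margulis, and S. Mozes, Ann. of Math. \textbf{161}, 679 (2005).
\bibitem{Ma} J. Marklof, Ann. of Math. \textbf{158}, 419 (2003).
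\bibitem{KMW} W. Kim, J. Marklof, and M. Welsh, arXiv:2601.03209.
\bibitem{Lu} C. Lutsko, arXiv:2609.03112.
\bibitem{Maj} Ya. G. Sinai, Adv. Soviet Math. \textbf{3}, 199 (1991); P. Major, Probab. Theory Relat. Fields \textbf{92}, 423 (1992).
\bibitem{BCMN} C. Borgs, J. Chayes, S. Mertens, and C. Nair, Random Struct. Algorithms \textbf{34}, 217 (2009).
\bibitem{DH} W. De Roeck and A. Hannani, arXiv:2506.13511.
\bibitem{TH} J. C. Talstra and F. D. M. Haldane, J. Phys. A \textbf{28}, 2369 (1995).
\bibitem{Lue} M. L\"uscher, Nucl. Phys. B \textbf{117}, 475 (1976).
\bibitem{Do} R. L. Dobrushin, Ukrain. Mat. Zh. \textbf{8}, 127 (1956).
\bibitem{BEK} P. Borwein, T. Erd\'elyi, and G. K\'os, Proc. London Math. Soc. \textbf{79}, 22 (1999).
\bibitem{BSW} A. Borichev, M. Sodin, and B. Weiss, in \emph{50 Years with Hardy Spaces} (Birkh\"auser, 2018).
\bibitem{Mo} H. L. Montgomery, Bull. Amer. Math. Soc. \textbf{84}, 547 (1978).
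\bibitem{Sa} P.-M. Samson, Ann. Probab. \textbf{28}, 416 (2000).
\bibitem{TV} V. Tarasov and A. Varchenko, arXiv:q-alg/9504011.
\bibitem{KR} A. N. Kirillov and N. Yu. Reshetikhin, J. Phys. A \textbf{20}, 1565 (1987).
\bibitem{KLWZ} I. Krichever, O. Lipan, P. Wiegmann, and A. Zabrodin, Commun. Math. Phys. \textbf{188}, 267 (1997).
\bibitem{KP} A. Kl\"umper and P. A. Pearce, Physica A \textbf{183}, 304 (1992).
\bibitem{Ga} M. Gaudin, Phys. Rev. Lett. \textbf{26}, 1301 (1971); M. Takahashi, Prog. Theor. Phys. \textbf{46}, 401 (1971).
\bibitem{KTT} A. Kuniba, T. Takagi, and A. Takenouchi, arXiv:math/0602481.
\bibitem{FGa} P. A. Ferrari and D. Gabrielli, Electron. J. Probab. \textbf{25} (2020).
\bibitem{IQDB} E. Ilievski, E. Quinn, J. De Nardis, and M. Brockmann, arXiv:1512.04454.
\end{thebibliography}
\end{document}
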